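\documentclass[11pt,leqno]{amsart}
\usepackage[top=2.5cm,bottom=2cm,left=2.5cm,right=2cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\TV}{\mathrm{TotVar}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\weaks}{\stackrel{*}{\rightharpoonup}}

\begin{document}

\title[Bounded solutions of Temple systems]{Uniqueness and non-uniqueness for merely bounded entropy solutions of Temple systems, and an application to traffic flows on networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{
\rightskip .85 cm
\leftskip .85 cm
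\parindent 0 pt
\begin{footnotesize}
We extend Kru\v{z}kov's uniqueness theorem to $N\times N$ systems of conservation laws of Temple class in one space dimension. First, we assume that each characteristic speed is monotone along its own wave curves, which covers genuinely nonlinear and linearly degenerate fields. We prove that bounded entropy solutions of arbitrary size are unique, that their primitives depend Lipschitz continuously on those of the data, and that they are given by a min-max formula of Lax type. Next, we obtain uniqueness and stability with no monotonicity assumption, for data of small oscillation. No bound on the total variation, Ole\u{\i}nik inequality or trace property is required. Existence and weak$^\ast$ compactness of entropy solutions hold for every Temple system. Uniqueness does not: we construct a smooth strictly hyperbolic $3\times3$ Temple system and a bounded datum with two solutions that dissipate every convex entropy. As an application, we treat a source-destination traffic model in which the populations of drivers have different speeds.

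\medskip\noindent
{\sc Keywords:} Temple systems, entropy solutions, uniqueness, non-uniqueness, Lax formula, source-destination model

\medskip\noindent
{\sc MSC (2020): 35L65, 35A02}

\end{footnotesize}
}

\section{Introduction and main results}
The results on systems of conservation laws are stated in \S\ref{ss:main}, and their consequence for a traffic model in \S\ref{ss:traffic}. A plan of the paper and a list of symbols follow.

\subsection{Bounded entropy solutions of Temple systems}\label{ss:main}
We deal with the Cauchy problem
\be\label{e:cl}
\partial_t u+\partial_x[f(u)]=0,\qquad u(0,\cdot)=u_0,\qquad u(t,x)\in\R^N .
\eq
If $N=1$, the entropy inequalities select exactly one bounded solution, by the theorem of Kru\v{z}kov~\cite{Kruzkov}. If $N>1$, the general uniqueness theory concerns solutions of bounded variation ($BV$)~\cite{Bressan,BDL}, and its extensions rely on trace or decay assumptions, see~\cite{BMV,CKV,CFK} and the references therein.

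The restriction to $BV$ matters in traffic models on networks, where junctions can make the total variation blow up~\cite{BressanYu}. Dovetta, Marconi and Spinolo~\cite{DMS} were able to work with merely bounded data in a source-destination model, whose equations on each road are
\be\label{e:sd}
\partial_t\rho+\partial_x[v(\rho)\rho]=0,\qquad \partial_t[\rho\theta_k]+\partial_x[v(\rho)\rho\theta_k]=0 .
\eq
They first solve the scalar law and then the linear equations, using~\cite{DMS2}. A similar splitting is used in~\cite{ACFS}. Away from vacuum, \eqref{e:sd} belongs to the class introduced by Temple~\cite{Temple}. This class also contains systems which do not split, such as those of multicomponent chromatography and electrophoresis. Our aim is to find out how far the theory of merely bounded solutions extends within it.

We use the name in the sense of~\cite[Chapter 13]{Serre}: there are Riemann coordinates whose level sets are hyperplanes. It is convenient to write this as follows.

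\begin{definition}\label{d:temple}
Let $A_i=[a_i^-,a_i^+]$, $i=1,\dots,N$, be nontrivial intervals. Let $f$ and $w=(w_1,\dots,w_N)$ be smooth near a compact set $K\subseteq\R^N$, and let $w$ be a diffeomorphism of $K$ onto $A_1\times\dots\times A_N$. We call~\eqref{e:cl} a Temple system on $K$ if there are smooth functions $l_i:A_i\to\R^N$, $c_i,d_i:A_i\to\R$ and $p_i,\sigma_i:A_i\times K\to\R$, with $p_i>0$, such that
\be\label{e:temple}
\eta_i(a,u):=l_i(a)\cdot u-c_i(a)=p_i(a,u)\,[w_i(u)-a],\qquad
l_i(a)\cdot f(u)-d_i(a)=\sigma_i(a,u)\,\eta_i(a,u).
\eq
\end{definition}

Differentiating in $u$, we see that $l_i(w_i(u))$ is a left eigenvector of $Df(u)$ with eigenvalue $\lambda_i(u):=\sigma_i(w_i(u),u)$. We do not require the eigenvalues to be distinct. Throughout the paper $\Lambda$ is a constant with $\Lambda>\max_i\max|\sigma_i|$.

\begin{definition}\label{d:entropy}
An entropy solution is a distributional solution $u\in L^\infty(]0,+\infty[\times\R;K)$ of the Cauchy problem~\eqref{e:cl} such that
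\be\label{e:entropy}
\partial_t|\eta_i(a,u)|+\partial_x\big[\sigma_i(a,u)|\eta_i(a,u)|\big]\le0\quad\text{in $\mathcal D'(]0,+\infty[\times\R)$, for every $i$ and $a\in A_i$.}
\eq
A potential of $u$ is a Lipschitz map $U:[0,+\infty[\times\R\to\R^N$ with $\partial_xU=u$ and $\partial_tU=-f(u)$.
\end{definition}

The potential exists and is unique up to a constant, and $U_0:=U(0,\cdot)$ is a primitive of $u_0$. If $N=1$, then~\eqref{e:entropy} is Kru\v{z}kov's condition. For strictly hyperbolic systems it is equivalent to the usual requirement that every convex entropy is dissipated, see Lemma~\ref{l:structure}.

Let us recall what is known. For $BV$ data of arbitrary size we refer to Serre~\cite{Serre87}, to Baiti and Bressan~\cite{BaitiBressan} and, without convexity assumptions, to Bianchini~\cite{Bianchini00}. Uniqueness results for genuinely nonlinear systems were obtained by Dafermos and Geng~\cite{DafermosGeng} and by Heibig~\cite{Heibig}. The works closest to ours are those of Bressan and Goatin~\cite{BressanGoatin} and Bianchini~\cite{Bianchini01}. The first constructs a semigroup on $L^\infty$ when all the fields are genuinely nonlinear, and characterizes its trajectories by Ole\u{\i}nik-type decay estimates. The second constructs a semigroup on $L^\infty$ when each field is genuinely nonlinear or linearly degenerate. To our knowledge, it has remained open whether the entropy inequalities alone determine a bounded solution.

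We say that the $i$-th family is \emph{monotone} if $\partial_a\sigma_i\ge0$ on $A_i\times K$, or $\partial_a\sigma_i\le0$ on $A_i\times K$. By Lemma~\ref{l:structure}, this holds whenever $\partial\lambda_i/\partial w_i$ does not change sign. In particular, genuinely nonlinear and linearly degenerate families are monotone. To deal with the other families we set $\kappa_i:=\max_{A_i}(|l_i''|+|c_i''|)$. We also fix $M\ge1$ such that
\be\label{e:M}
|u|,\ |A_i|,\ |l_i|,\ |l_i'|\le M,\qquad p_i\ge\frac1M,\qquad |z|\le M\max_{j}|l_j(a_j)\cdot z|
\eq
for every $i$, $u\in K$, $z\in\R^N$ and $(a_1,\dots,a_N)\in A_1\times\dots\times A_N$. Such a constant exists by Lemma~\ref{l:structure}. Our main result is the following.

\begin{theorem}\label{t:unique}
Consider a Temple system and assume that, for every $i$, either the $i$-th family is monotone or
\be\label{e:small}
\kappa_i|A_i|\le\frac{1}{6M^5}.
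\eq
If $U$ and $\tilde U$ are potentials of two entropy solutions, then
\be\label{e:stab}
|U(t,x)-\tilde U(t,x)|\le2M^2\max_{|y-x|\le\Lambda t}|U_0(y)-\tilde U_0(y)|\quad\text{for every $t\ge0$, $x\in\R$.}
\eq
In particular, every $u_0\in L^\infty(\R;K)$ has at most one entropy solution.
\end{theorem}

For system~\eqref{e:sd} away from vacuum, the functions $\eta_i$ are $\rho-a$ and $\rho\theta_k-a\rho$. Hence $\kappa_i=0$, and~\eqref{e:small} holds for every $v$. For a general system, \eqref{e:small} can be achieved by shrinking $A_i$.

\begin{corol}\label{c:small}
For every Temple system there is $\delta_0>0$ such that the entropy solution is unique whenever the essential oscillation of $w_i(u_0)$ is at most $\delta_0$ for each non-monotone family $i$.
\end{corol}

For monotone families, Theorem~\ref{t:unique} rests on a representation formula.

\begin{theorem}\label{t:lax}
Let $U$ be a potential of an entropy solution of a Temple system. If $\partial_a\sigma_i\ge0$, then for every $t>0$ and $x\in\R$
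\be\label{e:lax}
\min_{y\in\R}\ \max_{a\in A_i}\Big\{l_i(a)\cdot\big[U_0(y)-U(t,x)\big]+c_i(a)(x-y)-d_i(a)\,t\Big\}=0,
\eq
and the minimum is attained at some $y$ with $|y-x|\le\Lambda t$. If $\partial_a\sigma_i\le0$, the same holds with $\max_y\min_a$ in place of $\min_y\max_a$.
\end{theorem}

If $N=1$, then $l=1$, $c(a)=a$, $d=f$, and~\eqref{e:lax} is the formula of Lax~\cite{Lax}. If all the families are monotone, the $N$ equations~\eqref{e:lax} determine the vector $U(t,x)$. Indeed, if $z$ is the difference of two vectors satisfying them, then $l_i(\cdot)\cdot z$ must vanish somewhere on $A_i$ for every $i$, and so $z=0$ by~\eqref{e:M}.

Existence and compactness need neither monotonicity nor smallness.

\begin{theorem}\label{t:exist}
For every Temple system the following holds.
\begin{itemize}
\item[i)] Every $u_0\in L^\infty(\R;K)$ has an entropy solution, and every entropy solution belongs to $C^0([0,+\infty[;L^1_\loc(\R))$.
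\item[ii)] Every sequence $u^n$ of entropy solutions has a subsequence such that $u^n(t,\cdot)\weaks u(t,\cdot)$ for every $t\ge0$, where $u$ is an entropy solution.
\item[iii)] If in addition the initial data converge in $L^1_\loc(\R)$, then this subsequence converges in $C^0([0,T];L^1_\loc(\R))$ for every $T>0$.
\end{itemize}
\end{theorem}

Under the assumptions of Theorem~\ref{t:unique}, the entropy solutions therefore form a semigroup on $L^\infty(\R;K)$, which is continuous for both the strong and the weak$^\ast$ topology. In view of the scalar case and of~\cite{Bianchini00}, one could expect those assumptions to be superfluous. They are not.

\begin{theorem}\label{t:nonunique}
There are a smooth, strictly hyperbolic Temple system with $N=3$ and a compactly supported datum $u_0\in L^\infty(\R;K)$ with two distinct entropy solutions. The datum is piecewise constant, and its jumps accumulate only at the origin. Both solutions are limits in $C^0([0,T];L^1_\loc(\R))$, for every $T$, of entropy solutions whose data have finitely many jumps. The matrix $Df$ can be taken uniformly as close as we wish to $\mathrm{diag}(-1,0,1)$.
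\end{theorem}

By Lemma~\ref{l:structure}, this system has a uniformly convex entropy, and both solutions dissipate \emph{all} convex entropies. For ill-posedness phenomena in other one-dimensional systems we refer to Bressan and Shen~\cite{BressanShen}, and to~\cite{Krupa} for recent work based on convex integration. Our example does not use convex integration. We do not know whether one exists with $N=2$. We also stress that Definition~\ref{d:temple} excludes systems whose contact curves are not straight, such as the Aw--Rascle--Zhang model with a general pressure.

All the proofs start from one observation, Proposition~\ref{p:level}: the inequalities~\eqref{e:entropy} hold if and only if the level curves of the primitives of $\eta_i(a,u)$ can be continued backward to $t=0$. Several ingredients come from earlier work. The entropies in~\eqref{e:entropy} are classical, see~\cite{Serre87,Serre,JPP}. Primitives are used to handle one-dimensional transport equations with bounded coefficients in~\cite{DMS2}. Under~\eqref{e:small} we double the variables as in Crandall and Lions~\cite{CL}, with a penalization built from exact solutions in the spirit of Lions and Souganidis~\cite{LS}.

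\subsection{Application to a multi-path model with different speeds}\label{ss:traffic}
As in~\cite{DMS}, we consider a finite network of bounded roads with one source, in which every junction has a single incoming road. The $k$-th population of drivers follows a path $P_k$ from the source to a destination, $k=1,\dots,m$. In~\eqref{e:sd} all the populations have the same speed. We now give them distinct free speeds $V_k>0$, and on each road $I$ we impose
\be\label{e:multi}
\partial_t\rho_k+\partial_x\Big[\frac{V_k\rho_k}{1+\rho}\Big]=0\quad\text{for every $k$ with $I\subseteq P_k$},\qquad\rho:=\sum_{k:\,I\subseteq P_k}\rho_k .
\eq
This is the Langmuir system of chromatography. It is fully coupled, and all its waves move forward, as in the uncongested regime of~\cite{DMS}. We set $u_k:=\rho_k/(1+\rho)$, so that $V_ku_k$ is the flux of the $k$-th population, and rewrite~\eqref{e:multi} as
\be\label{e:multi2}
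\partial_xu_k+\partial_t\Big[\frac{u_k}{V_k(1-\sum_ju_j)}\Big]=0 .
\eq
We prescribe $u_k=\bar u_k$ at the source for all times $t\in\R$, and we treat $x$ as the evolution variable. A \emph{solution on the network} consists of an entropy solution of~\eqref{e:multi2} on each road, with densities bounded and bounded away from zero, such that the traces of $u_k$ agree at every junction of $P_k$.

\begin{corol}\label{c:network}
Fix $\ee>0$ and $\bar u_1,\dots,\bar u_m\in L^\infty(\R)$ with $\bar u_k\ge\ee$ and $\sum_k\bar u_k\le1-\ee$. Then there is exactly one solution on the network. If a sequence of such data, with the same $\ee$, converges weakly$^\ast$ or in $L^1_\loc(\R)$, then the fluxes at each point of the network converge in the same sense.
\end{corol}

\subsection*{Outline}
In \S\ref{s:overview} we recall some facts on Temple systems and on Hamilton--Jacobi equations. In \S\ref{s:level} we characterize entropy solutions by their level curves and prove Theorem~\ref{t:exist}. Theorem~\ref{t:lax} is proved in \S\ref{s:lax}, and Theorem~\ref{t:unique} and Corollary~\ref{c:small} in \S\ref{s:unique}. The counter-example is constructed in \S\ref{s:example}, and \S\ref{s:network} deals with the traffic model.

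\subsection*{Notation}
\subsubsection*{General mathematical symbols}
\begin{itemize}
\item $[z]^+$, $[z]^-$: the positive and negative parts of $z$, both nonnegative;
\item $\TV_J\,g$: the total variation of $g$ on the interval $J$;
\item $|J|$: the length of the interval $J$.
\end{itemize}
\subsubsection*{Symbols introduced in the present paper}
\begin{itemize}
\item $K,A_i,w_i,l_i,c_i,d_i,p_i,\eta_i,\sigma_i$: see Definition~\ref{d:temple};
\item $\Lambda$, $M$, $\kappa_i$: the constants fixed in \S\ref{ss:main};
\item $U$: a potential of $u$; for every $t$ we use the representative $u(t,\cdot)=\partial_xU(t,\cdot)$;
\item $\Phi_i^a$: the scalar potentials defined in~\eqref{e:phi}.
\end{itemize}

\section{Overview of previous results}\label{s:overview}
\subsection{The structure of Temple systems}
The following facts are classical, see~\cite[Chapter 13]{Serre}. We include the short proofs.

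\begin{lemma}\label{l:structure}
For a Temple system the following holds.
\begin{itemize}
\item[i)] The vectors $l_1(a_1),\dots,l_N(a_N)$ are a basis of $\R^N$ for every choice of $a_i\in A_i$.
\item[ii)] $K=\{u\in\R^N:\ \eta_i(a_i^-,u)\ge0\ge\eta_i(a_i^+,u)\text{ for every }i\}$. In particular, $K$ is convex.
\item[iii)] If $\partial\lambda_i/\partial w_i$ does not change sign on $K$, then the $i$-th family is monotone.
\item[iv)] There is a uniformly convex entropy. If the eigenvalues are distinct, a distributional solution with values in $K$ satisfies~\eqref{e:entropy} if and only if it dissipates every convex entropy of class $C^2$.
\end{itemize}
\end{lemma}

\begin{proof}
i) At $u=w^{-1}(a_1,\dots,a_N)$ we have $l_i(a_i)=p_i\nabla w_i$, and $w$ is a diffeomorphism.

ii) The inclusion $\subseteq$ follows from~\eqref{e:temple}. If $u$ satisfies the inequalities, then for each $i$ there is $a_i\in A_i$ with $l_i(a_i)\cdot u=c_i(a_i)$. By i), $u=w^{-1}(a_1,\dots,a_N)\in K$.

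iii) Let $u^a\in K$ be obtained from $u$ by replacing the coordinate $w_i$ with $a$. On the segment from $u$ to $u^a$ the coordinates $w_j$, $j\ne i$, are constant, so $u-u^a$ is an eigenvector for $\lambda_i$ all along it. Hence $f(u)-f(u^a)=\bar\lambda\,(u-u^a)$, where $\bar\lambda$ is the mean of $\lambda_i$ on the segment. Multiplying by $l_i(a)$ gives $\sigma_i(a,u)=\bar\lambda$, and the claim follows.

iv) Given continuous functions $g_i$ on $A_i$, set
$$
E(u):=\sum_i\int_{A_i}g_i(a)[\eta_i(a,u)]^+da,\qquad Q(u):=\sum_i\int_{A_i}g_i(a)\sigma_i(a,u)[\eta_i(a,u)]^+da .
$$
Then $\nabla E=\sum_i\int_{a_i^-}^{w_i}g_il_i\,da$, $\nabla Q=\nabla E\,Df$ and $D^2E=\sum_ig_i(w_i)\,l_i(w_i)\otimes\nabla w_i$. Thus $E$ is an entropy. It is convex if and only if all $g_i\ge0$, and uniformly convex if all $g_i=1$. Every distributional solution satisfies $\partial_t\eta_i+\partial_x[\sigma_i\eta_i]=0$. Hence~\eqref{e:entropy} is equivalent to the same inequality for $[\eta_i]^+$, or for $[\eta_i]^-$, and therefore to the dissipation of all convex entropies of the above form.

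If the eigenvalues are distinct, the Hessian of any $C^2$ entropy $E$ is diagonal in the basis of eigenvectors. This means that $d(\nabla E)=\sum_ig_i\,l_i(w_i)\,dw_i$ for some continuous functions $g_i$ of $w$. Since this form is closed, $l_i\,\partial_{w_j}g_i=l_j\,\partial_{w_i}g_j$ in the sense of distributions. By i), $g_i$ only depends on $w_i$. Hence $E$ has the above form, up to an affine function.
\end{proof}

\subsection{Scalar Hamilton--Jacobi equations}\label{ss:hj}
The following facts are only used in \S\ref{s:example}; see~\cite{CL,Lions}. Let $\varphi\in C^1(\R)$ satisfy $|\varphi'|\le\delta$. For a $1$-Lipschitz function $g:\R\to\R$, let $S^\varphi_\tau g$ be the viscosity solution at time $\tau$ of $\partial_\tau G=\varphi(\partial_\alpha G)$, $G(0,\cdot)=g$.
\begin{itemize}
\item[(V1)] $S^\varphi_\tau$ is a semigroup on $1$-Lipschitz functions, and $|S_\tau^\varphi g-g|\le\tau\max_{[-1,1]}|\varphi|$. Solutions are preserved by translations and by the scaling $G\mapsto sG(\cdot/s,\cdot/s)$.
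\item[(V2)] If $g\le\tilde g$ on $[\alpha-\delta\tau,\alpha+\delta\tau]$, then $S^\varphi_\tau g(\alpha)\le S^\varphi_\tau\tilde g(\alpha)$. If $g$ is affine with slope $a$, then $S^\varphi_\tau g=g+\tau\varphi(a)$.
\item[(V3)] If $\psi$ is convex and even, with Legendre transform $\psi^\ast$, then
$$
S^{-\psi}_\tau g(\alpha)=\inf_y\Big\{g(y)+\tau\psi^\ast\Big(\frac{\alpha-y}{\tau}\Big)\Big\},\qquad
S^{\psi}_\tau g(\alpha)=\sup_y\Big\{g(y)-\tau\psi^\ast\Big(\frac{\alpha-y}{\tau}\Big)\Big\}.
$$
\end{itemize}

\section{Level curves and proof of Theorem~\ref{t:exist}}\label{s:level}
\subsection{Preliminary results}
Given a Lipschitz map $U:[0,+\infty[\times\R\to\R^N$, we set
\be\label{e:phi}
\Phi_i^a(t,x):=l_i(a)\cdot U(t,x)-c_i(a)\,x+d_i(a)\,t,\qquad a\in A_i .
\eq
If $U$ is a potential of a distributional solution $u$ with values in $K$, then~\eqref{e:temple} gives
\be\label{e:dphi}
\partial_x\Phi_i^a=\eta_i(a,u),\qquad\partial_t\Phi_i^a=-\sigma_i(a,u)\,\eta_i(a,u)\qquad\text{a.e.}
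\eq
We say that a continuous function $\Phi$ \emph{has backward level curves} if for every $(t,x)$ there is a $\Lambda$-Lipschitz function $\gamma:[0,t]\to\R$ such that $\gamma(t)=x$ and $\Phi(\tau,\gamma(\tau))=\Phi(t,x)$ for every $\tau$. This is equivalent to the maximum principle
\be\label{e:mp}
\min_{|y-x|\le\Lambda(t-s)}\Phi(s,y)\le\Phi(t,x)\le\max_{|y-x|\le\Lambda(t-s)}\Phi(s,y)\quad\text{for every $0\le s<t$, $x\in\R$.}
\eq
Indeed, \eqref{e:mp} says that $\Phi(s,\cdot)$ attains the value $\Phi(t,x)$ within distance $\Lambda(t-s)$ of $x$. Iterating this on finer and finer partitions of $[0,t]$ and using the Arzel\`a--Ascoli theorem, we obtain $\gamma$.

Two level curves carrying different values cannot meet, so they keep their order. In particular, if $\Phi(0,\cdot)$ is nondecreasing, or nonincreasing, then so is $\Phi(t,\cdot)$ for every $t$.

\begin{lemma}\label{l:weight}
Let $r\ge0$ and $\sigma$ be bounded functions with $|\sigma|\le\Lambda$ and $\partial_tr+\partial_x[\sigma r]\le0$ on $]0,+\infty[\times\R$. Fix $0<s<t$, $x\in\R$, and let
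$$
\Delta:=\{(\tau,y):\ s\le\tau\le t,\ |y-x|\le\Lambda(t-\tau)\}.
$$
Let $W\ge0$ be a Lipschitz function on $\Delta$ which vanishes for $\tau=s$ and satisfies $r(\partial_tW+\sigma\partial_xW)\le0$ a.e. Then $rW=0$ a.e.\ on $\Delta$.
\end{lemma}

\begin{proof}
The function $\chi(\tau,y):=e^{-\tau}(\Lambda(t-\tau)-|y-x|)$ satisfies $\partial_t\chi+\sigma\partial_x\chi\le-\chi$ on $\Delta$. The product $W\chi$, extended by zero, is nonnegative, Lipschitz and compactly supported in the open half-plane. Using it as a test function we get
$$
0\le\iint_\Delta r\,\big(\partial_t[W\chi]+\sigma\partial_x[W\chi]\big)\le-\iint_\Delta rW\chi .\qedhere
$$
\end{proof}

\begin{proposition}\label{p:level}
Let $U:[0,+\infty[\times\R\to\R^N$ be Lipschitz, with $U_0'\in K$ a.e. Then $U$ is a potential of an entropy solution if and only if $\Phi_i^a$ has backward level curves for every $i$ and $a\in A_i$. In this case
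\be\label{e:mean}
\frac{U(t,x')-U(t,x)}{x'-x}\in K\quad\text{for every $t\ge0$ and $x\ne x'$.}
\eq
Moreover, if $w_i(u_0)$ takes values in a closed subinterval of $A_i$, so does $w_i(u)$.
\end{proposition}

\begin{proof}
{\sc Step 1:} assume that $U$ is a potential of an entropy solution, and let $\Phi:=\Phi^a_i$. Fix $0<s<t$ and let $k$ be the maximum in~\eqref{e:mp}. By~\eqref{e:entropy} and~\eqref{e:dphi}, Lemma~\ref{l:weight} applies with $r=|\partial_x\Phi|$, $\sigma=\sigma_i(a,u)$ and $W=[\Phi-k]^+$. Hence $\partial_x\Phi=0$ a.e.\ on $\Delta\cap\{W>0\}$, and by~\eqref{e:dphi} also $\partial_t\Phi=0$ there. Thus $\nabla W=0$ a.e.\ on $\Delta$, and $W(t,x)=0$. This is the upper bound in~\eqref{e:mp}. The lower bound is analogous, and the case $s=0$ follows by continuity.

{\sc Step 2:} from now on we assume that every $\Phi_i^a$ has backward level curves. The function $\Phi_i^a(0,\cdot)$ is nondecreasing for $a=a_i^-$ and nonincreasing for $a=a_i^+$. The same then holds at every time, which by Lemma~\ref{l:structure} ii) gives~\eqref{e:mean}. The last assertion follows in the same way, using the endpoints of the subinterval.

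Let $(t,x)$, $t>0$, be a differentiability point of $U$. Set $u:=\partial_xU(t,x)$ and $a:=w_i(u)$. Then $\partial_x\Phi_i^a(t,x)=0$. Since $\Phi_i^a$ is constant along a Lipschitz curve ending at $(t,x)$, also $\partial_t\Phi_i^a(t,x)=0$. As $d_i(a)=l_i(a)\cdot f(u)$, this reads $l_i(w_i(u))\cdot[\partial_tU+f(u)]=0$. It holds for every $i$, so $\partial_tU=-f(u)$. Hence $u=\partial_xU$ is a distributional solution with datum $U_0'$.

{\sc Step 3:} we prove~\eqref{e:entropy}. Write $\Phi:=\Phi_i^a$ and $\sigma:=\sigma_i(a,u)$. Fix a test function $\zeta\ge0$ supported in the interior of a compact rectangle $[0,T]\times J$. Let $\ee>0$ be so small that $\ee\Lambda|\partial_x\zeta|$ and $\ee|\partial_t\zeta|$ are at most $1/2$. We claim that, for every $\tau\in[0,T]$,
\be\label{e:tv}
\TV_J\,\Phi\big(\tau+\ee\zeta(\tau,\cdot),\cdot\big)\le\TV_J\,\Phi(\tau,\cdot).
\eq
To compute the left hand side, if it is not zero, it is enough to use partitions $x_0<\dots<x_q$ of $J$ in which consecutive values differ. Follow the level curves from the points $(\tau+\ee\zeta(\tau,x_j),x_j)$ back to time $\tau$. Since $\ee\Lambda|\partial_x\zeta|<1$, two consecutive curves are in the right order at the last time at which both are defined, and they never meet. Their feet form a partition of $J$, with the same endpoints, on which $\Phi(\tau,\cdot)$ takes the same values. This proves~\eqref{e:tv}.

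We integrate~\eqref{e:tv} in $\tau$, use~\eqref{e:dphi}, and change variable to $t=\tau+\ee\zeta(\tau,x)$ on the left. We obtain
$$
\int_0^T\!\!\int_J|\partial_x\Phi|(t,x)\left[\frac{1-\ee\,\sigma(t,x)\,\partial_x\zeta(\tau,x)}{1+\ee\,\partial_t\zeta(\tau,x)}-1\right]dx\,dt\le0 .
$$
Dividing by $\ee$ and letting $\ee\to0^+$ gives $\iint|\partial_x\Phi|(\partial_t\zeta+\sigma\partial_x\zeta)\ge0$, which is~\eqref{e:entropy}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:exist}}
{\sc Step 1:} existence. We use the Lax--Friedrichs scheme for the potential. Fix $h>0$ and consider the nodes $(nh,j\Lambda h)$ with $n\ge0$ and $n+j$ even. Set $U_j^0:=U_0(j\Lambda h)$ and
$$
U_j^{n+1}:=\frac{U^n_{j+1}+U^n_{j-1}}2-hf(\bar u_j^n),\qquad\bar u_j^n:=\frac{U^n_{j+1}-U^n_{j-1}}{2\Lambda h}.
$$
Let $\Phi^n_j$ be given by~\eqref{e:phi} at the nodes. As long as $\bar u_j^n\in K$, \eqref{e:temple} yields
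$$
\Phi_j^{n+1}=\frac12\Big(1-\frac{\sigma_i(a,\bar u_j^n)}{\Lambda}\Big)\Phi^n_{j+1}+\frac12\Big(1+\frac{\sigma_i(a,\bar u_j^n)}{\Lambda}\Big)\Phi^n_{j-1}.
$$
Thus $\Phi_j^{n+1}$ lies between $\Phi^n_{j-1}$ and $\Phi^n_{j+1}$, and monotonicity in $j$ is preserved. Taking $a=a_i^\pm$ and using Lemma~\ref{l:structure} ii), we see by induction that $\bar u_j^n\in K$ for all $n$ and $j$. Hence the grid functions are Lipschitz, uniformly in $h$. Along a sequence $h\to0$ they converge locally uniformly to a Lipschitz map $U$ with $U(0,\cdot)=U_0$. The discrete maximum principle gives~\eqref{e:mp} in the limit, and Proposition~\ref{p:level} applies.

{\sc Step 2:} proof of ii). The potentials $U^n$ of $u^n$, normalized by $U^n(0,0)=0$, are uniformly Lipschitz. A subsequence converges locally uniformly to some $U$. Both~\eqref{e:mp} and~\eqref{e:mean} pass to the limit, so $U$ is a potential of an entropy solution $u$.

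{\sc Step 3:} assume in addition that $u_0^n\to u_0$ in $L^1_\loc$, and let $t_n\to t$. Fix $i$, $a$ and a compact interval $J$. Let $g_n$ and $h_n$ be the functions~\eqref{e:phi} associated with $U^n$ at the times $t_n$ and $0$. Let $g$ and $h$ be those associated with $U$ at the times $t$ and $0$. We claim that
\be\label{e:strict}
\limsup_{n\to\infty}\TV_J\,g_n\le\TV_J\,g .
\eq
Let $J'$ be the set of points at distance at most $\Lambda\sup_nt_n$ from $J$, and fix $\ee>0$. Since $h_n\to h$ in $W^{1,1}(J')$, there is a continuous piecewise affine function $P$, with $m$ pieces, such that $\TV_{J'}(h_n-P)<\ee$ for large $n$.

Choose $x_0<\dots<x_q$ in $J$ such that consecutive values of $g_n$ differ and $\sum_j|g_n(x_{j+1})-g_n(x_j)|\ge\TV_J\,g_n-\ee$. The level curves provide points $y_0<\dots<y_q$ in $J'$ with $h_n(y_j)=g_n(x_j)$. We group the intervals $[y_j,y_{j+1}]$ into at most $2m$ blocks of consecutive intervals, so that each block is either a single interval or lies in one affine piece of $P$. On a block $[y_j,y_{j'}]$, the sum of the moduli of the increments of $h_n$ is at most
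$$
|h_n(y_{j'})-h_n(y_j)|+2\,\TV_{[y_j,y_{j'}]}(h_n-P),
$$
and the first term equals $|g_n(x_{j'})-g_n(x_j)|$. Summing over the blocks we get
$$
\TV_J\,g_n\le3\ee+\TV_J\,g+4m\max_J|g_n-g| .
$$
This proves~\eqref{e:strict}.

{\sc Step 4:} conclusion. Let $\{\nu_x\}$ be a Young measure generated by a subsequence of $u^n(t_n,\cdot)$. Its barycenter is $u(t,x)$. By~\eqref{e:strict} and Jensen's inequality, for a.e.\ $x$ we have
$$
\langle\nu_x,|\eta_i(a,\cdot)|\rangle=|\langle\nu_x,\eta_i(a,\cdot)\rangle|\quad\text{for every $i$ and every rational $a\in A_i$.}
$$
Hence none of the functions $w_i-a$ changes sign on the support of $\nu_x$, and $\nu_x$ is a Dirac mass. We conclude that $u^n(t_n,\cdot)\to u(t,\cdot)$ in $L^1_\loc$ whenever $t_n\to t$. For the constant sequence $u^n=u$, this is the time continuity in i). For a general sequence it then gives iii). \qed

\section{Proof of Theorem~\ref{t:lax}}\label{s:lax}
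We drop the index $i$ and assume that $\partial_a\sigma\ge0$. The other case is reduced to this one by replacing $w$ with $-w$ and $(l,c,d)(a)$ with $-(l,c,d)(-a)$.

\subsection{Preliminary results}
\begin{lemma}\label{l:back}
For every $t>0$ and $x\in\R$ there is $y$ with $|y-x|\le\Lambda t$ such that $\Phi^a(0,y)\le\Phi^a(t,x)$ for every $a\in A$.
\end{lemma}

\begin{proof}
Assume the contrary. By compactness there are $\ee>0$ and $a^-=a_1<\dots<a_m=a^+$ such that each $y$ with $|y-x|\le\Lambda t$ satisfies $\Phi^{a_k}(0,y)\ge\Phi^{a_k}(t,x)+2\ee$ for some $k$. Set
$$
W(\tau,y):=\prod_{k=1}^m\big[\Phi^{a_k}(t,x)+\ee-\Phi^{a_k}(\tau,y)\big]^+ .
$$
If $s>0$ is small, $W$ vanishes on the base of the triangle $\Delta$ of Lemma~\ref{l:weight}. Since $W(t,x)>0$, the set $\Omega:=\Delta\cap\{W>0\}$ has positive measure. By~\eqref{e:dphi},
$$
\partial_t\Phi^{a_k}+\sigma(a_j,u)\,\partial_x\Phi^{a_k}=[\sigma(a_j,u)-\sigma(a_k,u)]\,\eta(a_k,u).
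$$
Assume that $w(u)$ belongs to $[a_{j-1},a_j]$ or to $[a_j,a_{j+1}]$. Then both factors on the right are nonnegative for $k<j$, and both are nonpositive for $k>j$. Therefore
\be\label{e:sign}
\partial_tW+\sigma(a_j,u)\,\partial_xW\le0\quad\text{a.e.\ where $w(u)\in[a_{j-1},a_j]$ or $w(u)\in[a_j,a_{j+1}]$.}
\eq

We show by induction that $w(u)\ge a_j$ a.e.\ on $\Omega$. This is trivial for $j=1$. Assume it for $j-1$ and set $r:=[\eta(a_j,u)]^-$. On $\Omega\cap\{r>0\}$ we have $a_{j-1}\le w(u)<a_j$, so~\eqref{e:sign} holds. On $\Delta\setminus\Omega$ we have $\nabla W=0$ a.e. Lemma~\ref{l:weight} gives $r=0$ a.e.\ on $\Omega$, as required.

Hence $w(u)=a^+$ a.e.\ on $\Omega$. A downward induction with $r:=[\eta(a_j,u)]^+$ shows in the same way that $w(u)=a^-$ a.e.\ on $\Omega$. This is a contradiction.
\end{proof}

The next lemma says that the sublevel sets of $\Phi^a$ cannot close up as time increases.

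\begin{lemma}\label{l:forward}
For every $a\in A$, $y\in\R$ and $t>0$ there is a $\Lambda$-Lipschitz function $\gamma:[0,t]\to\R$ such that $\gamma(0)=y$ and $\Phi^a(\tau,\gamma(\tau))\le\Phi^a(0,y)$ for every $\tau$.
\end{lemma}

\begin{proof}
By iteration and the Arzel\`a--Ascoli theorem, it is enough to show that
$$
\min_{|x-y|\le\Lambda(t-s)}\Phi^a(t,x)\le\Phi^a(s,y)\quad\text{for every $0\le s<t$ and $y\in\R$.}
$$
Assume instead that $\Phi^a(t,\cdot)>k>\Phi^a(s,y)$ on this interval. Let $\gamma_\pm$ be backward level curves from the points $(t,y\pm\Lambda(t-s))$. On $[s,t]$ we have $\gamma_-\le y\le\gamma_+$, and $\Phi^a>k$ along both curves. On $[s,t]\times\R$ we define $W:=[k-\Phi^a]^+$ between the curves and $W:=0$ elsewhere. This function is Lipschitz and compactly supported, $W(t,\cdot)=0$, and $W(s,y)>0$.

The function $Z:=-\partial_a\Phi^a$ is Lipschitz, with $\partial_xZ=-\partial_a\eta$ and $\partial_tZ=\partial_a[\sigma\eta]$. Green's formula, which extends to Lipschitz functions by mollification, gives
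\be\label{e:green}
-\int_\R W\,\partial_xZ\,(s,x)\,dx=\int_s^t\!\!\int_\R\big(\partial_tW\partial_xZ-\partial_xW\partial_tZ\big)=\iint_{\{W>0\}}\eta^2\,\partial_a\sigma\ge0 .
\eq
On the other hand, fix $z>0$ and let $]x_1,x_2[$ be a connected component of $\{W(s,\cdot)>z\}$. The mean value $\bar u$ of $u(s,\cdot)$ on $]x_1,x_2[$ belongs to $K$ by~\eqref{e:mean}. Since $\Phi^a(s,x_1)=\Phi^a(s,x_2)$, we have $\eta(a,\bar u)=0$, that is $w(\bar u)=a$. As $\partial_a\eta$ is affine in $u$,
$$
\int_{x_1}^{x_2}\partial_xZ(s,x)\,dx=-(x_2-x_1)\,\partial_a\eta(a,\bar u)=(x_2-x_1)\,p(a,\bar u)\ge\frac{x_2-x_1}{M}.
$$
We sum over the components and integrate in $z$. This gives $\int W\partial_xZ\,(s,x)\,dx\ge M^{-1}\int W(s,x)\,dx>0$, which contradicts~\eqref{e:green}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lax}}
The expression in braces in~\eqref{e:lax} equals $\Phi^a(0,y)-\Phi^a(t,x)$. In view of Lemma~\ref{l:back}, we only have to rule out that, for some $y$,
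\be\label{e:contra}
\Phi^a(0,y)<\Phi^a(t,x)\quad\text{for every $a\in A$.}
\eq
Assume~\eqref{e:contra}. Let $A_L$ be the set of $a\in A$ for which some curve as in Lemma~\ref{l:forward} satisfies $\gamma(t)\le x$. Define $A_R$ in the same way with $\gamma(t)\ge x$. These sets cover $A$ by Lemma~\ref{l:forward}, and they are closed by the Arzel\`a--Ascoli theorem.

They are also disjoint. Otherwise, for some $a$, a backward level curve of $\Phi^a$ from $(t,x)$ would start between two curves issuing from $(0,y)$, and so it would meet one of them. This is incompatible with~\eqref{e:contra}.

Finally, $\Phi^{a^-}(t,\cdot)$ is nondecreasing and $\Phi^{a^+}(t,\cdot)$ is nonincreasing. Hence~\eqref{e:contra} forces $a^-\in A_L$ and $a^+\in A_R$. This contradicts the connectedness of $A$. \qed

\section{Proof of Theorem~\ref{t:unique} and of Corollary~\ref{c:small}}\label{s:unique}
\subsection{Proof of Theorem~\ref{t:unique}}
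Fix $(t_0,x_0)$ and set
$$
J_t:=\{x:\ |x-x_0|\le\Lambda(t_0-t)\},\qquad D:=U-\tilde U,\qquad E:=\max_{J_0}|D(0,\cdot)| .
$$
We fix any $B>2M^2E$ and show that $|D(t,\cdot)|<B$ on $J_t$ for every $t\le t_0$. This implies~\eqref{e:stab}. Assume by contradiction that there is a first time $t_\ast\in\,]0,t_0]$ at which $\max_{J_{t_\ast}}|D(t_\ast,\cdot)|=B$. We will prove that
\be\label{e:goal}
\min_{a\in A_i}l_i(a)\cdot D(t_\ast,x)\le ME+\frac{B}{2M}\quad\text{for every $i$ and $x\in J_{t_\ast}$.}
\eq
In Steps 1--3 we drop the index $i$. We write $\tilde\Phi^a$ for the functions~\eqref{e:phi} associated with $\tilde U$.

{\sc Step 1:} monotone families. Assume that $\partial_a\sigma\ge0$. Theorem~\ref{t:lax}, applied to $\tilde U$, gives $y\in J_0$ such that $\tilde\Phi^a(0,y)\le\tilde\Phi^a(t_\ast,x)$ for every $a$. Applied to $U$, it gives $a$ such that $\Phi^a(t_\ast,x)\le\Phi^a(0,y)$. For this $a$,
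$$
l(a)\cdot D(t_\ast,x)=\Phi^a(t_\ast,x)-\tilde\Phi^a(t_\ast,x)\le l(a)\c\cdot D(0,y)\le ME .
$$
If $\partial_a\sigma\le0$, we first choose $y\in J_0$ with $\Phi^a(t_\ast,x)\le\Phi^a(0,y)$ for every $a$, and then $a$ with $\tilde\Phi^a(0,y)\le\tilde\Phi^a(t_\ast,x)$. The conclusion is the same.

{\sc Step 2:} we now consider a family satisfying~\eqref{e:small}. Set $\ee:=B/(M|A|^2)$. For $t\le t_\ast$ and $x,\tilde x\in J_t$ define
$$
G(a;t,x,\tilde x):=\Phi^a(t,x)-\tilde\Phi^a(t,\tilde x)+\frac\ee2(a-a^-)^2 .
$$
We claim that $G(\cdot\,;t,x,\tilde x)$ has a unique minimum point on $A$. Let $\xi:=x-\tilde x$. By~\eqref{e:mean} there is $\bar u\in K$ with $U(t,x)-U(t,\tilde x)=\xi\bar u$, and so
\be\label{e:G}
G(a;t,x,\tilde x)=\xi\,\eta(a,\bar u)+l(a)\cdot D(t,\tilde x)+\frac\ee2(a-a^-)^2,\qquad|D(t,\tilde x)|\le B .
\eq
We have $|\partial_a^2\eta|\le M\kappa$, and $-\partial_a\eta(a,\bar u)=p(a,\bar u)\ge1/M$ at $a=w(\bar u)$. By~\eqref{e:small}, it follows that $-\partial_a\eta(\cdot,\bar u)\ge1/(2M)$ on all of $A$.

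If $|\xi|>2M(MB+\ee|A|)$, then $\partial_aG$ does not vanish, and $G$ is strictly monotone in $a$. Otherwise we use $B=M\ee|A|^2\le M^2\ee|A|$ and get
$$
|\partial_a^2G-\ee|\le2M^2\kappa\,(MB+\ee|A|)+\kappa B\le5M^5\kappa|A|\,\ee<\ee ,
$$
so $G$ is strictly convex in $a$. The claim follows in both cases.

{\sc Step 3:} we show that the continuous function
$$
m(t):=\max_{x,\tilde x\in J_t}\ \min_{a\in A}G(a;t,x,\tilde x)
$$
is nonincreasing on $[0,t_\ast]$. Fix $t\in\,]0,t_\ast]$, a maximizing pair $(x,\tilde x)$, and the corresponding unique minimum point $a_\ast$. Let $\gamma$ and $\tilde\gamma$ be backward level curves of $\Phi^{a_\ast}$ from $(t,x)$ and of $\tilde\Phi^{a_\ast}$ from $(t,\tilde x)$. They satisfy $\gamma(\tau),\tilde\gamma(\tau)\in J_\tau$. For $0\le h\le t$ set
$$
G_h(a):=G\big(a;t-h,\gamma(t-h),\tilde\gamma(t-h)\big),
$$
and let $a_h$ be a minimum point of $G_h$.

By the choice of the curves, $G_h(a_\ast)=G_0(a_\ast)$. Since $\partial_a\Phi^a$ and $\partial_a\tilde\Phi^a$ are Lipschitz in $(t,x)$, we also have $|\partial_a(G_h-G_0)|\le Ch$ for some constant $C$. Therefore
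$$
m(t-h)\ge G_h(a_h)\ge G_0(a_h)-Ch|a_h-a_\ast|\ge m(t)-Ch|a_h-a_\ast| .
$$
The uniqueness of $a_\ast$ implies that $a_h\to a_\ast$ as $h\to0^+$. Thus the upper left Dini derivative of $m$ is nonpositive at every point of $]0,t_\ast]$, and $m$ is nonincreasing.

Choosing $a=w(\bar u)$ in~\eqref{e:G} at time $0$, we find $m(0)\le ME+\ee|A|^2/2=ME+B/(2M)$. Choosing $\tilde x=x$, we find $\min_al(a)\cdot D(t_\ast,x)\le m(t_\ast)$. This proves~\eqref{e:goal}.

{\sc Step 4:} conclusion. Exchanging $U$ and $\tilde U$, we obtain~\eqref{e:goal} for $-D$ as well. Fix $x\in J_{t_\ast}$. By continuity in $a$, for every $i$ there is $a_i\in A_i$ such that $|l_i(a_i)\cdot D(t_\ast,x)|\le ME+B/(2M)$. The last inequality in~\eqref{e:M} gives $|D(t_\ast,x)|\le M^2E+B/2<B$. This contradicts the definition of $t_\ast$. \qed

\subsection{Proof of Corollary~\ref{c:small}}
Choose $\delta_0>0$ such that $6M^5\kappa_i\delta_0\le1$ for every $i$. For each non-monotone family, replace $A_i$ with a nontrivial closed subinterval of length at most $\delta_0$ which contains the essential range of $w_i(u_0)$. By Proposition~\ref{p:level}, every entropy solution with datum $u_0$ takes values in the corresponding subset of $K$. The restricted system satisfies~\eqref{e:M} with the same $M$, and its constants $\kappa_i$ are not larger. Hence Theorem~\ref{t:unique} applies. \qed

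\section{An example of non-uniqueness}\label{s:example}
\subsection{Construction roadmap}
We perturb three linear transport equations with speeds $-1$, $0$ and $1$. The coupling is cyclic: a wave of the family $i$ is modified only when it crosses a wave of the family $i+1$, with indices taken modulo $3$. Each crossing is described exactly by a scalar Hamilton--Jacobi equation.

The datum consists of infinitely many generations of waves, indexed by $k\le0$. Each generation is a rescaled copy of the others, and contains a $1$-bump, a train of $2$-bumps and a $3$-bump. A train which is still intact lowers the $1$-bump of its generation. The lowered $1$-bump is too weak to erase the $3$-bump, which then erases the train of the next generation. If instead the train has been erased, the $1$-bump erases the $3$-bump, and the next train survives.

Trains must therefore be alternately present and erased. Since there is no first generation, both parities are possible. The main difficulty is that each generation has to control a \emph{larger} one. The required amplification comes from a rapidly oscillating Hamiltonian in the first family, which is where~\eqref{e:small} fails most strongly. The sensitivity of such Hamiltonians to oscillating signals is also the reason for the regularity assumptions in the pathwise theory of~\cite{LS}.

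\subsection{Technical details}
{\sc Step 1:} the system. Fix $0<\delta\le1/10$ and set
$$
H_3:=\frac{32000}{\delta},\qquad H_1:=\frac{64H_3}{63\,\delta},\qquad\nu:=\frac{H_1}{8n},
$$
where the integer $n$ is so large that
\be\label{e:nu}
2\pi^2H_1\nu/\delta^2\le1/4 .
\eq
We define
$$
\varphi_1(a):=\nu\sin\frac{\delta a}\nu,\qquad\varphi_2=\varphi_3:=-\psi,\qquad\psi(a):=\delta\big(\sqrt{a^2+10^{-4}}-10^{-2}\big).
$$
Thus $\varphi_i(0)=0$ and $|\varphi_i'|\le\delta$. Let $(\mu_1,\mu_2,\mu_3):=(-1,0,1)$, let $e_1,e_2,e_3$ be the canonical basis, and set
$$
A_i:=[-1,1],\qquad l_i(a):=e_i-\varphi_i(a)e_{i+1},\qquad c_i(a):=a,\qquad d_i(a):=\mu_ia .
$$
Given $w\in[-1,1]^3$, we define $u$ and $f$ by the linear systems $l_i(w_i)\cdot u=w_i$ and $l_i(w_i)\cdot f=\mu_iw_i$. These are uniquely solvable, and all the components of $u$ and $f$ are at most $1/(1-\delta)$ in modulus. Since $\partial_a\eta_i=-1-\varphi_i'u_{i+1}<0$, the map $w\mapsto u$ is a diffeomorphism onto its image $K$. Hence $f$ is a smooth function of $u$.

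Let $\omega_i$ be the difference quotient of $\varphi_i$ between $a$ and $w_i$. Then~\eqref{e:temple} holds with
$$
p_i=1+\omega_iu_{i+1},\qquad\sigma_i=\frac{\mu_i+\omega_if_{i+1}}{1+\omega_iu_{i+1}},\qquad|\sigma_i-\mu_i|\le\frac{2\delta}{1-2\delta}\le\frac14 .
$$
We have obtained a strictly hyperbolic Temple system with $Df=\mathrm{diag}(-1,0,1)+O(\delta)$, and we can take $\Lambda=2$. In the coordinates $\alpha_i:=x-\mu_it$ we have
\be\label{e:phiex}
\Phi_i^a=U_i-a\,\alpha_i-\varphi_i(a)\,U_{i+1}.
\eq

{\sc Step 2:} a single crossing. A \emph{bump} is a nonnegative, compactly supported, $1$-Lipschitz function on $\R$ which is first nondecreasing and then nonincreasing. Its \emph{height} is its maximum. A \emph{tent} of height $H$ is a translate of $[H-|\alpha|]^+$.

Let $g$ and $h$ be finite sums of bumps with non-overlapping supports, and let $\varphi$ be one of the $\varphi_i$. We define a function $G(\alpha,\beta)$ as follows. For $\beta$ to the left of the support of $h$ we set $G(\cdot,\beta):=g$. On each interval $[\beta_0,\beta_1]$ on which $h$ is monotone we set
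$$
G(\cdot,\beta):=S^{\pm\varphi}_{|h(\beta)-h(\beta_0)|}\,G(\cdot,\beta_0),
$$
with the sign $+$ if $h$ is nondecreasing there and the sign $-$ otherwise. For $\beta$ to the right of the support of $h$, we call $G(\cdot,\beta)$ the \emph{outgoing profile}. By (V1), $|\partial_\alpha G|\le1$ and $|\partial_\beta G|\le\delta$.

\begin{lemma}\label{l:crossing}
The following holds.
\begin{itemize}
\item[i)] For $|a|\le1$, the function $G-a\alpha-\varphi(a)h(\beta)$ has level curves going backward in $\beta$ from every point, along which $|d\alpha|\le\delta|d\beta|$. The support of $G(\cdot,\beta)$ stays within distance $\delta\,\TV\,h$ of that of $g$. If $g$ is a bump, so is $G(\cdot,\beta)$, and its height does not increase.
\item[ii)] Let $\varphi=-\psi$, and let $h$ be a single bump of height $D$. Then $[g-\delta D]^+\le G(\cdot,\beta)\le g$, and each bump of $g$ remains a bump. If the supports of the bumps of $g$ have length at most $2H$, and $\delta D\ge H$, then the outgoing profile is at most $H/100$.
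\item[iii)] Let $\varphi=\varphi_1$, let $g$ be a tent of height $H_1s$, and let $h$ be a sum of $n$ bumps. If their heights are at most $s/100$, the outgoing height is at least $\frac{63}{64}H_1s$. If their heights belong to $[s/2,s]$, the outgoing height is at most $\frac{15}{16}H_1s$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Comparison with affine functions, by (V2), gives the analogue of~\eqref{e:mp} with radius $\delta|h(\beta)-h(\beta')|$ whenever $h$ is monotone between $\beta'$ and $\beta$. This yields the level curves and, for $a=0$, the bounds on the support and on the height. If $g$ is a bump, the level curves of $G$ show that there are no points $\alpha<\alpha'<\alpha''$ such that $G(\alpha',\beta)$ is smaller than both $G(\alpha,\beta)$ and $G(\alpha'',\beta)$. Hence $G(\cdot,\beta)$ is a bump.

ii) The profile evolves first by $S^{-\psi}_\tau$ and then by $S^\psi_\tau$, with $0\le\tau\le D$. Since $\psi^\ast(0)=0$, (V3) shows that it decreases in the first phase and increases in the second. It also shows that $S_D^\psi S_D^{-\psi}g\le g$. Together with (V1) and $G\ge0$, this gives the two-sided bound. In particular, $G$ vanishes at the endpoints of the bumps of $g$. Level curves with positive values cannot cross these points, so the argument in i) applies to each bump.

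For the last claim, note that $\psi(a)\ge\delta|a|-\delta/100$, and so $\psi^\ast\le\delta/100$ on $[-\delta,\delta]$. Every point is within distance $H$ of a zero of $g$. Hence (V3) gives $S^{-\psi}_{H/\delta}g\le H/100$, and this bound persists by (V2).

iii) By scaling and translation, we may assume that $s=1$ and $g=[H-|\alpha|]^+$, where $H:=H_1$. There are $2n$ phases, and the duration of each is the height of a bump of $h$. In the first case, (V1) shows that the profile changes by at most $2n\nu/100=H/400$, which proves the claim.

In the second case, let $g_j$ be the profile after $j$ phases. By (V1),
\be\label{e:tail}
g_j(\alpha)\le2n\nu=H/4\quad\text{for $|\alpha|\ge H$.}
\eq
We prove by induction on $j\le2n$ that
\be\label{e:parabola}
g_j(\alpha)\le P_j(\alpha):=H-\frac{j\nu}4-\frac{\alpha^2}{8H}\quad\text{for $|\alpha|\le2H$.}
\eq
This is clear for $j=0$. For $H\le|\alpha|\le2H$ it follows from~\eqref{e:tail}, because $P_j\ge7H/16$ there.

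Assume~\eqref{e:parabola} for some $j$, and fix $|\alpha_0|\le H$. We have $g_{j+1}=S^{\pm\varphi_1}_Dg_j$ with $1/2\le D\le1$. There is $a$ such that $\pm\varphi_1(a)=-\nu$ and $|a-P_j'(\alpha_0)|\le\pi\nu/\delta$; in particular $|a|\le1$. The tangent line to $P_j$ with slope $a$ lies above $g_j$ on $[-2H,2H]$. At $\alpha_0$ it exceeds $P_j$ by
$$
2H\,\big(a-P_j'(\alpha_0)\big)^2\le2\pi^2H\nu^2/\delta^2\le\nu/4,
$$
owing to~\eqref{e:nu}. By (V2), $g_{j+1}(\alpha_0)\le P_j(\alpha_0)+\nu/4-\nu D\le P_{j+1}(\alpha_0)$. This proves~\eqref{e:parabola}. For $j=2n$, \eqref{e:tail} and~\eqref{e:parabola} give $g_{2n}\le15H/16$.
\end{proof}

{\sc Step 3:} the initial datum. For every integer $k\le0$ we set
$$
R_k:=1000^k,\qquad s_k:=\frac{R_k}{200(n+H_1)},\qquad(x_1,x_2,x_3):=(3,1,-2).
$$
The initial profile of the \emph{wave} $(i,k)$ is centered at $x_iR_k$. For $i=1,3$ it is a tent of height $H_is_k$. For $i=2$ it is a train of $n$ adjacent tents of height $s_k$. The $i$-th component of $U_0$ is the sum of the profiles of the waves $(i,k)$, $k\le0$. We define $U_0^m$ in the same way, using only $-m\le k\le0$.

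All these profiles have disjoint supports. Hence $u_0:=U_0'$ only takes the values $0$ and $\pm e_i$. These belong to $K$, since $w(0)=0$ and $w(\pm e_i)=\pm e_i$. Also, $(U_0^m)'\to u_0$ in $L^1(\R)$.

The wave $(i,k)$ will travel in the strip
$$
\Sigma_{i,k}:=\{(t,x):\ |\alpha_i-x_iR_k|<R_k/100\}.
$$
The closures of the strips of one family are pairwise disjoint, and no two closures meet at $t=0$. Moreover, no point belongs to the closures of $\Sigma_{1,j}$, $\Sigma_{2,k}$ and $\Sigma_{3,q}$. Indeed, since $\alpha_1-2\alpha_2+\alpha_3=0$, such a point would give
$$
|3R_j-2R_k-2R_q|\le\tfrac{4}{100}\max\{R_j,R_k,R_q\}.
$$
This is impossible, because every nonempty partial sum of $3,-2,-2$ has modulus at least $1$.

The crossings of two strips are therefore pairwise disjoint parallelograms. The centers of those in $\{t>0\}$ have the following times:
\be\label{e:times}
\begin{array}{ll}
\text{$(1,k)$ crosses $(2,j)$ at}\quad t=3R_k-R_j,&\text{for $j\le k$ only;}\\[2pt]
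\text{$(2,k)$ crosses $(3,j)$ at}\quad t=R_k+2R_j;\\[2pt]
\text{$(3,k)$ crosses $(1,j)$ at}\quad t=R_k+\frac32R_j .
\end{array}
\eq

{\sc Step 4:} we construct a map $U=U^m$ with initial value $U_0^m$. We only use the finitely many strips with $k\ge-m$. Outside the strips of the family $i$ we set $U_i:=0$. On the parts of $\Sigma_{i,k}$ which lie outside the strips of the family $i+1$, we set $U_i:=g(\alpha_i)$, where $g$ is the current profile of the wave.

We treat the crossings in the order of the times~\eqref{e:times}. Consider the crossing of $\Sigma_{i,k}$ with a strip of the family $i+1$. Let $\beta:=\pm\alpha_{i+1}$, with the sign such that $\beta$ increases with $t$ for fixed $\alpha_i$. No strip of the family $i+2$ meets this crossing, so $U_{i+1}=h(\beta)$ there, for a profile $h$ which has already been determined. We set $U_i:=G(\alpha_i,\beta)$, with $G$ as in {\sc Step 2} and $\varphi=\varphi_i$. The outgoing profile becomes the current profile of the wave $(i,k)$.

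By Lemma~\ref{l:crossing}, the waves of the families $1$ and $3$ remain bumps, those of the family $2$ remain sums of $n$ bumps, and heights do not increase. The supports of the profiles of the families $2$ and $3$ do not grow. The support of the profile of $(1,k)$ grows on each side by at most $\delta\sum_{j\le k}2ns_j\le ns_k$. Hence the wave $(i,k)$ stays in $\{|\alpha_i-x_iR_k|\le R_k/200\}$, and the construction is consistent. The map $U$ is Lipschitz, with $|\partial_tU_i|,|\partial_xU_i|\le1+\delta\le2$.

{\sc Step 5:} $U^m$ is a potential of an entropy solution. By Proposition~\ref{p:level}, we have to find backward level curves of the functions~\eqref{e:phiex}. It is enough to find a short one from each point with $t>0$, because a maximal one then reaches $t=0$.

In a strip $\Sigma_{i,k}$, the component $U_{i+1}$ is a function of $\beta$ which vanishes outside the crossings. Lemma~\ref{l:crossing} i) provides level curves with $|d\alpha_i|\le\delta|d\beta|$. Since $\beta=\pm\alpha_i+|\mu_i-\mu_{i+1}|\,t$, along such a curve $t$ increases with $\beta$, and
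$$
|dx|\le\Big(1+\frac{2\delta}{1-\delta}\Big)|dt|\le2|dt| .
$$
Near a point outside the strips of the family $i$ we have $U_i=0$. There $\Phi_i^0=0$, while for $a\ne0$
$$
-\Phi_i^a/a=\alpha_i+\frac{\varphi_i(a)}{a}\,U_{i+1}.
$$
The $x$-derivative of this function is at least $1-2\delta$, and its $t$-derivative is at most $1+2\delta$ in modulus. Hence its level sets are locally $2$-Lipschitz graphs over the $t$-axis.

{\sc Step 6:} the trains alternate. Consider the train $(2,k)$ when it crosses the wave $(1,k)$, at time $2R_k$. We say that it is \emph{on} if all its bumps have height at least $s_k/2$, and \emph{off} if all have height at most $s_k/100$. From~\eqref{e:times} we read the following.
\begin{itemize}
\item When $(2,k)$ acts on $(1,k)$, it has been modified only by the waves $(3,j)$ with $j<k$.
\item When $(1,k)$ acts on $(3,k)$, at time $\frac52R_k$, it has been modified only by $(2,k)$.
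\item When $(3,k)$ acts on $(2,k+1)$, at time $1002R_k$, it has been modified only by the waves $(1,j)$ with $j\le k$.
\end{itemize}
We use Lemma~\ref{l:crossing} ii) and iii), together with the identities
$$
\sum_{j<k}s_j=\frac{s_k}{999},\qquad H_3=\frac{63}{64}\,\delta H_1,\qquad\delta H_3s_k=32\,s_{k+1}.
$$

Assume that $(2,k)$ is on. Then $(1,k)$ is lowered to a height of at most $\frac{15}{16}H_1s_k$. When $(3,k)$ reaches $(2,k+1)$, its height is therefore at least
$$
H_3s_k-\delta H_1s_k\Big(\frac{15}{16}+\frac1{999}\Big)=\delta H_1s_k\Big(\frac3{64}-\frac1{999}\Big)\ge\frac{H_3s_k}{32}=\frac{s_{k+1}}{\delta}.
$$
By Lemma~\ref{l:crossing} ii), the train $(2,k+1)$ is off.

Assume that $(2,k)$ is off. Then $(1,k)$ keeps a height of at least $\frac{63}{64}H_1s_k=H_3s_k/\delta$, and it reduces the height of $(3,k)$ to at most $H_3s_k/100$. Each bump of $(2,k+1)$ thus loses at most
$$
\delta H_3s_k\Big(\frac1{100}+\frac1{999}\Big)=32\,s_{k+1}\Big(\frac1{100}+\frac1{999}\Big)<\frac{s_{k+1}}2 .
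$$
Hence the train $(2,k+1)$ is on.

{\sc Step 7:} conclusion of the proof of Theorem~\ref{t:nonunique}. In $U^m$ the train $(2,-m)$ is on, because no wave modifies it before it meets $(1,-m)$. By {\sc Step 6}, the train $(2,0)$ is on if $m$ is even and off if $m$ is odd. It is not modified between the times $3/2$ and $2$. Therefore
$$
\max_{|x-1|\le1/100}U_2^m(3/2,x)\ \begin{cases}\ \ge s_0/2&\text{if $m$ is even,}\\ \ \le s_0/100&\text{if $m$ is odd.}\end{cases}
$$
We extract one locally uniformly convergent subsequence with $m$ even and one with $m$ odd. By Theorem~\ref{t:exist}, the limits are potentials of entropy solutions with datum $u_0$, and the solutions converge in $C^0([0,T];L^1_\loc(\R))$. The two limit potentials agree at $t=0$ and differ at $t=3/2$. Hence the two solutions are distinct. \qed

\section{The multi-path model: proof of Corollary~\ref{c:network}}\label{s:network}
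{\sc Step 1:} a single road. We label the populations on the road so that $0=:V_0<V_1<\dots<V_N$. The densities are bounded and bounded away from zero if and only if $u$ takes values in a compact subset of the open simplex $\mathcal S:=\{u:\ u_k>0,\ \sum_ku_k<1\}$. Set
$$
\eta(a,u):=1-\sum_k\frac{V_ku_k}{V_k-a}=1-\sum_ku_k-a\sum_k\frac{u_k}{V_k-a}.
$$
For $u\in\mathcal S$ we have $\partial_a\eta<0$, and $\eta(\cdot,u)$ has exactly one zero $w_i(u)$ in each interval $]V_{i-1},V_i[$. Thus
$$
\eta(a,u)=\prod_i\frac{w_i(u)-a}{V_i-a}.
$$
Conversely, given any $w_i\in\,]V_{i-1},V_i[$, the partial fraction expansion of this product determines a point $u\in\mathcal S$. Hence $w$ is a diffeomorphism of $\mathcal S$ onto $\prod_i\,]V_{i-1},V_i[$. In particular, each compact subset of $\mathcal S$ is contained in a set $K=w^{-1}(A_1\times\dots\times A_N)\subseteq\mathcal S$.

Let $f$ be the flux in~\eqref{e:multi2}, and write $\eta(a,u)=l(a)\cdot u+1$. The second expression for $\eta$ gives
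$$
l(a)\cdot f(u)+\frac1a=\sigma(a,u)\,\eta(a,u),\qquad\sigma(a,u):=\frac1{a\,(1-\sum_ku_k)} .
$$
With the roles of $t$ and $x$ exchanged, \eqref{e:multi2} is therefore a Temple system on $K$, and all its families are monotone. The notion of entropy solution does not depend on the choice of $K$, because~\eqref{e:entropy} holds with equality when $\eta(a,u)$ has constant sign. The proofs of Theorems~\ref{t:unique} and~\ref{t:exist} apply unchanged when the evolution variable ranges over a bounded interval.

{\sc Step 2:} the network. We argue by induction, starting from the source. Assume that the datum at the entrance of a road takes values in a compact subset of $\mathcal S$. By {\sc Step 1} there is an entropy solution on the road. It is unique, because any two solutions take values in a common set $K$.

The trace at the exit takes values in a set $K$ which only depends on the given compact subset. The datum for an outgoing road consists of some components of this trace. It therefore takes values in a fixed compact subset of the corresponding simplex, and the induction continues. By uniqueness and by Theorem~\ref{t:exist} ii) and iii), weak$^\ast$ convergence and $L^1_\loc$ convergence propagate from the entrance of each road to all its points. \qed

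\end{document}
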